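\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\bmin}{\underline{b}}
\newcommand{\tv}{\tilde{v}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{First-Price Position Auctions with Log-Concave Weights\\ Are $1-1/e^2$ Efficient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The generalized first-price mechanism allocates positions efficiently when bidders are symmetric. We determine how much welfare it can lose when they are not. If values are independent and the weights of the positions are log-concave, then every Bayes-Nash equilibrium obtains at least a $1-1/e^2\approx 0.865$ fraction of the optimal welfare, and this constant is best possible. Log-concave weights include geometric and linear decay, any number of identical units, and all auctions with two positions. The constant was previously established only for a single item, by Jin and Lu, and the guarantee known for position auctions was $1-1/e\approx 0.632$. The proof compares all bidders to one fictitious outsider and needs no regularity of distributions or strategies. It also gives a short proof of the guarantee for a single item, and extends to an auctioneer who misspecifies the weights.

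\medskip
\noindent\emph{Keywords:} Position auctions; First-price auctions; Price of anarchy; Asymmetric bidders
\end{abstract}

\section{Introduction}

D\"utting, Fischer, and Parkes~\cite{DFP} make a case for charging bidders their bids in a position auction. They show that the generalized first-price (GFP) mechanism retains an efficient Bayes-Nash equilibrium under a wider range of modeling errors than the Vickrey-Clarke-Groves mechanism. Their argument concerns bidders with identically distributed values. When the distributions differ, equilibria are typically inefficient, and they are hard to describe even for one item and two uniformly distributed values~\cite{KZ}. The case for the GFP mechanism then depends on how much welfare its equilibria can lose. We answer this question exactly for a class of position auctions that contains the most common specifications.

\subsection{The Model}

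We work in the model of Edelman, Ostrovsky, and Schwarz~\cite{EOS} and Varian~\cite{Var}. There are $k$ positions with weights $\beta_1\geq\dots\geq\beta_k>0$, and bidder~$i$ values position~$s$ at $\beta_s v_i$. The values $v_i$ are private and independent, and each has its own arbitrary distribution. The GFP mechanism ranks bidders by their bids, and a bidder who bids~$b$ and obtains position~$s$ pays $\beta_s b$. As in~\cite{DFP}, we also consider an auctioneer who only has an estimate~$\alpha$ of~$\beta$ and charges $\alpha_s b$ instead.

We assume that $\beta$ is \emph{log-concave}, meaning that $\beta_{s+1}/\beta_s$ is non-increasing in~$s$. If $\beta_s$ is the probability that a user reaches position~$s$, this says that users become no less likely to stop as they move down the page. The condition holds for geometric decay, a standard model of click-through rates~\cite{FBP}, and for linear decay. It holds for $\beta_1=\dots=\beta_k$, where the mechanism is the pay-as-bid auction of $k$ units to unit-demand bidders. It also holds for every~$\beta$ when $k\leq 2$.

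\subsection{Results}

Our main result, Theorem~\ref{thm:main} in Section~\ref{sec:correct}, is that every Bayes-Nash equilibrium of the GFP mechanism has expected welfare at least $1-1/e^2$ times the optimum. Equilibria may be mixed, distributions may have atoms and gaps, and ties may be broken arbitrarily. Jin and Lu~\cite{JL} have shown that the constant cannot be improved for a single item. Additional positions with log-concave weights thus leave the worst case unchanged.

The proof does not attempt to describe equilibria. It introduces an outsider who bids optimally against all $n$ actual bidders, and shows that no actual bidder who can win bids more than the outsider would with the same value. This gives a common lower bound on the values of all winners. We then bound the probability that a bidder with a high value loses, again in terms of the outsider alone. An exact counting identity corrects for losers who would not have deserved a position anyway. What remains is one inequality in one variable for each position, which we prove with an explicit potential function.

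In Section~\ref{sec:misspecified} we allow $\alpha\neq\beta$. If the differences between consecutive weights are estimated correctly up to a factor of~$D$, then every equilibrium obtains a $(1-1/e^2)/D$ fraction of the optimal welfare. This applies whether or not an efficient equilibrium exists.

Our results do not cover weights that fail to be log-concave, such as $\beta_s=1/s$ with $k\geq 3$. Log-concavity enters the proof only through Lemma~\ref{lem:outsider}, and we do not know whether Theorem~\ref{thm:main} needs it. Nor do we treat errors that are small relative to the weights but large relative to their differences.

\subsection{Related Work}

For symmetric bidders the GFP mechanism has a unique equilibrium, which is efficient~\cite{CH}. For asymmetric bidders, the smoothness framework of Syrgkanis and Tardos~\cite{ST} and the covering arguments of Hartline, Hoy, and Taggart~\cite{HHT} give a guarantee of $1-1/e$ for first-price mechanisms, including the GFP mechanism. De Keijzer et al.~\cite{KMST} obtain the same constant for multi-unit auctions. To our knowledge no better guarantee was available for position auctions with several positions. The constant $1-1/e$ is tight when values are correlated, already for one item~\cite{Syr}, so an improvement has to make use of independence.

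For a single item such an improvement was found by Hoy, Taggart, and Wang~\cite{HTW}, who proved a bound of $0.743$. Jin and Lu~\cite{JL} then established the tight bound of $1-1/e^2$, by a long sequence of reductions that transform an arbitrary single-item equilibrium into the worst one. Their work is the closest to ours. We use their result only for tightness, but we owe them the constant, and for $k=1$ our outsider corresponds to their \emph{pseudo bidder}. Three further ingredients are standard: the view of a position auction as a random multi-unit auction, ironing in the sense of Myerson~\cite{Mye}, and the preservation of log-concavity under convolution~\cite{KG}.

Hartline, Shah, and vonAllmen~\cite{HSV} have recently studied $k$-unit first-price auctions as the supply grows large, whereas our bound holds for each~$k$ and for unequal weights. Kroll, Sch\"afer, and Tsikiridis~\cite{KST} give tight bounds for position auctions with budgets, which concern liquid welfare and coarse correlated equilibria. Welfare guarantees for the generalized second-price mechanism were obtained by Caragiannis et al.~\cite{CKK}.

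\section{Preliminaries}

There are $k$ positions and $n\geq k$ bidders. The weights satisfy $1=\beta_1\geq\dots\geq\beta_k>0$. We set $\beta_s=0$ for $s>k$ and write $\delta_s=\beta_s-\beta_{s+1}$. The values $v_1,\dots,v_n$ are non-negative and independent and have finite means. We write $v_{(r)}$ for the $r$th highest of them, and $\E[X;A]$ for $\E[X\one_A]$.

The \emph{$\alpha$-GFP mechanism} collects bids $b_i\geq 0$ and assigns positions in non-increasing order of bids. Ties are resolved by any rule, possibly randomized, that depends only on the bids. Bidder~$i$ has utility $\beta_s v_i-\alpha_s b_i$ in position~$s$, and utility zero without a position. When $\alpha=\beta$ we speak simply of the GFP mechanism. Bidders may randomize independently, so a strategy profile gives rise to independent pairs $(v_i,b_i)$. It is a \emph{Bayes-Nash equilibrium} if for each~$i$, with probability one, $b_i$ maximizes expected utility for value~$v_i$ against the bids of the others. We denote the expected welfare of the profile by $\SW$, and the optimal expected welfare by $\OPT=\sum_r\beta_r\E[v_{(r)}]$.

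Let $K$ be a random variable, independent of everything else, with $\Pr[K=s]=\delta_s$ and thus $\Pr[K\geq s]=\beta_s$. We say that a bidder \emph{wins} if it is ranked among the first~$K$, and that it \emph{loses} otherwise. The probability of winning is then the expected weight of the position obtained. For $t\geq 0$, let $M_t$ be the number of bidders with value above~$t$ and $H_t$ the number of winners with value above~$t$. Then
\begin{equation}\label{eq:layers}
	\OPT=\int_0^\infty\E[\min(K,M_t)]\,dt
	\qquad\text{and}\qquad
	\SW=\int_0^\infty\E[H_t]\,dt.
\end{equation}

Let $N(b)$ be the number of bids above~$b$, and $N_{-i}(b)$ the number of those made by bidders other than~$i$. Let $T$ be the $K$th highest bid. Define
\[
	B_i(b)=\Pr[b_i\leq b],\qquad
	x_i(b)=\Pr[N_{-i}(b)<K],\qquad
	G(b)=\Pr[N(b)<K]=\Pr[T\leq b].
\]
These functions are non-decreasing and right-continuous, and by independence
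\begin{equation}\label{eq:sandwich}
	B_i(b)\,x_i(b)\leq G(b)\leq x_i(b).
\end{equation}
The probability $y_i(b)$ that bidder~$i$ wins with bid~$b$ satisfies $y_i(b)\leq x_i(b)\leq y_i(b')$ whenever $b<b'$. Finally let $\bmin=\inf\{b\geq 0: G(b)>0\}$, so that $T\geq\bmin$ almost surely.

\section{Correctly Specified Weights}
\label{sec:correct}

In this section $\alpha=\beta$. We first look at a special case that explains the constant, and then give the proof in general.

\subsection{One Position and One Strong Bidder}
\label{sec:example}

The calculation in this subsection is informal and is not used later. Let $k=1$, and let bidder~$1$ have a fixed value~$v$ that exceeds all other values. Assume that all bid distributions are smooth and that each bidder's first-order condition holds throughout the range of bids.

Here $x_j=G/B_j$, so $x_j'/x_j\leq G'/G$. A bidder~$j$ who bids~$b$ has value $b+x_j(b)/x_j'(b)$, which is therefore at least $b+G(b)/G'(b)$. Write this lower bound as $b+\theta(v-b)$. If bidder~$1$ loses to a bid of~$b$, the welfare lost is at most $(1-\theta)(v-b)$. The first-order condition of bidder~$1$ is $x_1'/x_1=1/(v-b)$, so this happens with probability $B_1x_1'\,db=\theta\,dG$. The expected loss is thus at most
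\[
	\int (v-b)\,\theta(1-\theta)\,dG,
	\qquad\text{where}\qquad
	db=(v-b)\,\theta\,\frac{dG}{G}.
\]
Taking $\theta=1/2$ would maximize the integrand, but a large~$\theta$ also drives up~$b$ and reduces all later losses. The worst trade-off is $\theta=(2+\ln G)/(4+\ln G)$ for $G\in[e^{-2},1]$. It gives a loss of $v/e^2$ and describes the limiting instance of Jin and Lu.

\subsection{The General Case}
\label{sec:general}

\begin{theorem}\label{thm:main}
	Let $\beta$ be log-concave and let the values be independent. Then every Bayes-Nash equilibrium of the GFP mechanism satisfies $\SW\geq(1-1/e^2)\,\OPT$. The constant cannot be improved, even for $k=1$.
\end{theorem}

Two difficulties separate the special case from the theorem. The first is that we cannot rely on first-order conditions, because a bidder may skip a range of bids and still win or lose against bids in that range. We use only comparisons between pairs of bids, and replace $b+G/G'$ by its ironed version. The second is that many bidders may have high values. Which of them deserve a position is correlated with the bids they face, and the $r$th of them may only be charged a loss in proportion to~$\beta_r$. We avoid having to identify these bidders by counting all losers with high values and subtracting the number that could not have been accommodated.

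Fix an equilibrium. Call a pair $(v,b)$ \emph{played} by bidder~$i$ if $b$ is a best response for value~$v$ and $B_i(b)>0$. The pair $(v_i,b_i)$ is played almost surely. We need three properties of such pairs.

\begin{lemma}\label{lem:played}
	Let $(v,b)$ be played by bidder~$i$.
	\begin{enumerate}
		\item[(a)] If $y_i(b)>0$, then $b\leq v$ and $(v-b)x_i(b)\geq(v-a)x_i(a)$ for all $a<b$.
		\item[(b)] If $b<v$, then $y_i(b)=x_i(b)$ and $(v-b)x_i(b)\geq(v-a)x_i(a)$ for all $a>b$.
		\item[(c)] If $v>\bmin$ and $(v',b')$ is played by bidder~$i$ with $v'<v$, then $b'\leq b$.
	\end{enumerate}
\end{lemma}
\begin{proof}
	Deviating to bids slightly above~$a$ shows that $(v-b)y_i(b)\geq(v-a)x_i(a)$ for all $a\geq 0$. Together with $y_i\leq x_i$, and with the choices $a=v$ and $a=b$, this gives (a) and~(b).

	For (c), any $a\in(\bmin,v)$ has $x_i(a)\geq G(a)>0$, so $y_i(b)>0$. Adding the two best-response conditions gives $y_i(b)\geq y_i(b')$. If $b'>b$, then $y_i(b')=y_i(b)>0$, and value~$v'$ would strictly prefer $b$ to~$b'$.
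\end{proof}

We also need the following comparison of winning probabilities, which is proved in Appendix~\ref{app:ratio}. Write $G_s(b)=\Pr[N(b)<s]$, so that $G=\sum_s\delta_sG_s$.

\begin{lemma}\label{lem:ratio}
	Let $a<b$. Then $G_s(a)G_{s'}(b)\leq G_s(b)G_{s'}(a)$ for all $s<s'$. If $\beta$ is log-concave, then $G(a)x_i(b)\leq G(b)x_i(a)$ for all~$i$.
\end{lemma}

Now imagine an \emph{outsider} with value $t\geq\bmin$ who bids against all $n$ bidders and wins all ties. Its optimal utility is
\[
	u_0(t)=\max_{b\geq 0}\,(t-b)G(b).
\]
We have $u_0(\bmin)=0$. For $t>\bmin$ the maximum is positive, and by upper semicontinuity on $[0,t]$ there is a largest maximizer $b_0(t)\in[\bmin,t)$. Let $g(t)=G(b_0(t))>0$ be the corresponding probability of winning. No actual bidder is more aggressive than the outsider.

\begin{lemma}\label{lem:outsider}
	Let $t>\bmin$, and let $(v,b)$ be played by bidder~$i$ with $v\leq t$ and $y_i(b)>0$. Then $b\leq b_0(t)$.
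\end{lemma}
\begin{proof}
	Let $a=b_0(t)$ and suppose that $b>a$. By Lemma~\ref{lem:played}(a), and because $t\geq v$ and $x_i(b)\geq x_i(a)$, we have $(t-b)x_i(b)\geq(t-a)x_i(a)$. Multiplying by $G(b)$ and using Lemma~\ref{lem:ratio},
	\[
		(t-b)G(b)\,x_i(b)\geq(t-a)G(a)\,x_i(b).
	\]
	Since $x_i(b)>0$, the bid~$b$ is a larger maximizer than~$a$, a contradiction.
\end{proof}

It will be convenient to index the outsider's behavior by its probability of winning. The function $u_0$ is convex and has subgradient $g(t)$ at~$t$. Hence $g$ is non-decreasing and $u_0(t)=\int_{\bmin}^t g$. Moreover $g(t)\geq u_0(t)/t\to 1$ as $t\to\infty$. For $z\in(0,1)$, and for $z=1$ if $g$ attains that value, let
\[
	\psi(z)=\inf\{t>\bmin: g(t)\geq z\}
	\qquad\text{and}\qquad
	c(z)=\frac{1}{z}\int_0^z\psi(z')\,dz'.
\]
These are the value and the bid of the outsider at winning probability~$z$, after ironing. Both are non-decreasing, $\bmin\leq c\leq\psi$, and $c(0+)=\bmin$. The function~$c$ is locally absolutely continuous, and almost everywhere
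\begin{equation}\label{eq:cprime}
	c'(z)=\frac{\psi(z)-c(z)}{z}.
\end{equation}
We have $zc(z)=z\bmin+\int_{\bmin}^\infty(z-g(t))^+dt$, and this equals $zt-u_0(t)$ whenever $t=\psi(z)$ or $z=g(t)$. It follows that
\begin{equation}\label{eq:envelope}
	c(g(t))=b_0(t)
	\qquad\text{and}\qquad
	(\psi(z)-b)\,G(b)\leq(\psi(z)-c(z))\,z\quad\text{for all $b\geq 0$.}
\end{equation}
For $v>\psi(z)$ define, in analogy with Section~\ref{sec:example},
\[
	\theta(v,z)=\frac{\psi(z)-c(z)}{v-c(z)}\in[0,1]
	\qquad\text{and}\qquad
	\ell(v,z)=(v-\psi(z))\,\theta(v,z),
\]
and let $\ell(v,z)=0$ for $v\leq\psi(z)$. Since $c\leq\psi$, the function $\ell(v,z)$ is non-decreasing in~$v$.

The next lemma takes the place of the strong bidder's first-order condition. Its proof is given in Appendix~\ref{app:loser}.

\begin{lemma}\label{lem:loser}
	Let $t>\bmin$, and let $(v,b)$ be played by bidder~$i$ with $v>t$. Then
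	\[
		\Pr[\text{$i$ loses},\ T\leq b_0(t)\mid v_i=v,\ b_i=b]
		\leq\int_{\{z<g(t)\,:\;c(z)>b\}}\frac{\theta(v,z)}{\Pr[b_i<c(z)]}\,dz.
	\]
\end{lemma}

The denominator suggests conditioning on low bids. For each~$z$ let $\tv^z_1,\dots,\tv^z_n$ be independent, where $\tv^z_i$ is distributed as $v_i$ conditioned on $b_i<c(z)$, and is zero if this event has probability zero. Write $\tv^z_{(r)}$ for the $r$th highest of these variables.

Let $Z=G(T-)+\xi\cdot(G(T)-G(T-))$ be the quantile of~$T$, where $\xi$ is uniform on $(0,1)$ and independent of everything else. Then $Z$ is uniform on $(0,1)$, and for each~$b$ the events $T\leq b$ and $Z\leq G(b)$ agree almost surely. For $r\in\{1,\dots,n\}$ let
\[
	\omega_r(z)=\Pr[K\geq r\mid Z=z].
\]
The following lemma, proved in Appendix~\ref{app:surplus}, bounds from below the number of bidders with high values for whom there is no room.

\begin{lemma}\label{lem:surplus}
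	Let $t>\bmin$. Then $\Pr[\tv^z_i>t]\leq\Pr[v_i>t]$ for all $i$ and~$z$, and
	\[
		\E[(M_t-K)^+;\,T\leq b_0(t)]
		\geq\int_0^{g(t)}\sum_{r=1}^n\Pr[\tv^z_{(r)}>t]\,(1-\omega_r(z))\,dz.
	\]
\end{lemma}

The constant comes from the following inequality, one instance of which is needed for each position.

\begin{lemma}\label{lem:potential}
	For all $v\geq 0$ and all~$r$, $\int_0^1\ell(v,z)\,\omega_r(z)\,dz\leq e^{-2}\beta_r v$.
\end{lemma}
\begin{proof}
	For $r>k$ we have $\omega_r=0$. Let $r\leq k$ and
	\[
		\gamma(z)=\frac{1}{\beta_r}\int_0^z\omega_r(z')\,dz'=\Pr[Z\leq z\mid K\geq r].
	\]
	We first show that $\gamma(z)/z$ is non-increasing. At a point $z=G(b)>0$,
	\[
		\frac{\beta_r\gamma(z)}{z}
		=\frac{\sum_{s\geq r}\delta_sG_s(b)}{\sum_{s<r}\delta_sG_s(b)+\sum_{s\geq r}\delta_sG_s(b)},
	\]
	which is non-increasing in~$b$ by the first part of Lemma~\ref{lem:ratio}. By continuity the monotonicity extends to the points $G(b-)$. On an interval $[G(b-),G(b)]$ the function $\gamma$ is affine. There $\gamma(z)/z$ moves monotonically between its values at the endpoints, and is constant if $G(b-)=0$. This proves the claim. In particular $\gamma(z)\geq z>0$, and $\gamma'(z)\leq\gamma(z)/z$ almost everywhere.

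	Define $V$ on $(0,1]$ by
	\[
		V(p)=\begin{cases}
			e^{-2} & \text{if $p\leq e^{-2}$,}\\[.5ex]
			\dfrac{-p\ln p}{4+\ln p} & \text{if $p\geq e^{-2}$.}
		\end{cases}
	\]
	For $p\geq e^{-2}$ and $a=(2+\ln p)/(4+\ln p)$ we have $V(p)/p=1-2a$ and $V'(p)=-a^2$. Thus $V$ is continuously differentiable and $0\leq V\leq e^{-2}$. Moreover, for all $\theta\in[0,1]$,
	\begin{equation}\label{eq:hjb}
		\theta\,\frac{V(p)}{p}-V'(p)\geq\theta(1-\theta).
	\end{equation}
	Indeed, the two sides differ by $(\theta-a)^2$ when $p\geq e^{-2}$, and the left-hand side is at least~$\theta$ when $p\leq e^{-2}$.

	On the interval of all~$z$ with $\psi(z)<v$, consider $\Phi(z)=(v-c(z))V(\gamma(z))$. Write $\theta=\theta(v,z)$, and note that $\ell(v,z)=(v-c)\theta(1-\theta)$. By \eqref{eq:cprime}, the inequality $1/z\geq\gamma'/\gamma$, and~\eqref{eq:hjb}, almost everywhere
	\[
		-\Phi'
		=(v-c)\Bigl(\theta\,\frac{V(\gamma)}{z}-V'(\gamma)\gamma'\Bigr)
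		\geq(v-c)\Bigl(\theta\,\frac{V(\gamma)}{\gamma}-V'(\gamma)\Bigr)\gamma'
		\geq\ell(v,z)\,\gamma'.
	\]
	The function $\Phi$ is locally absolutely continuous and takes values in $[0,e^{-2}v]$, and $\ell(v,z)$ vanishes outside the interval. Integrating and multiplying by~$\beta_r$ proves the lemma.
\end{proof}

We can now bound the loss that occurs when the lowest winning bid is at most the outsider's bid. The following lemma, like Lemmas~\ref{lem:loser} and~\ref{lem:surplus}, uses the equilibrium only through parts (b) and~(c) of Lemma~\ref{lem:played}.

\begin{lemma}\label{lem:main}
	Let $L_t=\E[\min(K,M_t)-H_t;\,T\leq b_0(t)]$. Then $\int_{\bmin}^\infty L_t\,dt\leq e^{-2}\,\OPT$.
\end{lemma}
\begin{proof}
	Fix $t>\bmin$. We start from the identity
	\[
		\min(K,M_t)-H_t=(M_t-H_t)-(M_t-K)^+,
	\]
	in which $M_t-H_t$ is the number of losers with value above~$t$. Averaging Lemma~\ref{lem:loser} over $(v_i,b_i)$ and summing over~$i$,
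	\[
		\E[M_t-H_t;\,T\leq b_0(t)]
		\leq\int_0^{g(t)}\sum_{i=1}^n\E\bigl[\theta(\tv^z_i,z);\,\tv^z_i>t\bigr]\,dz.
	\]
	Reorder this sum by the rank of the values and subtract the bound of Lemma~\ref{lem:surplus}. This gives
	\[
		L_t\leq\int_0^{g(t)}\sum_{r=1}^n\E\bigl[\theta(\tv^z_{(r)},z)-1+\omega_r(z);\,\tv^z_{(r)}>t\bigr]\,dz.
	\]
	For $\theta,\omega\in[0,1]$ we have $\theta-1+\omega\leq\theta\omega$. We replace the integrand by this non-negative upper bound and integrate over~$t$. Since $z\leq g(t)$ implies $t\geq\psi(z)$, the values of~$t$ that contribute for given $z$ and $\tv^z_{(r)}$ lie between $\psi(z)$ and $\tv^z_{(r)}$. Hence
	\[
		\int_{\bmin}^\infty L_t\,dt
		\leq\sum_{r=1}^n\int_0^1\E\bigl[\ell(\tv^z_{(r)},z)\bigr]\,\omega_r(z)\,dz.
	\]
	By the first part of Lemma~\ref{lem:surplus} and independence, $\Pr[\tv^z_{(r)}>t]\leq\Pr[v_{(r)}>t]$ for all $t>\bmin$. The function $\ell(\cdot,z)$ is continuous and non-decreasing and vanishes on $[0,\bmin]$, so we may replace $\tv^z_{(r)}$ by $v_{(r)}$. The latter does not depend on~$z$, and Lemma~\ref{lem:potential} yields
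	\[
		\int_{\bmin}^\infty L_t\,dt
		\leq\sum_{r=1}^n\E\Bigl[\int_0^1\ell(v_{(r)},z)\,\omega_r(z)\,dz\Bigr]
		\leq e^{-2}\sum_{r=1}^n\beta_r\E[v_{(r)}].\qedhere
	\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Every winner bids at least~$T$, and almost surely every winner~$i$ has $y_i(b_i)>0$. For $t<\bmin$, Lemma~\ref{lem:played}(a) thus shows that all winners have value above~$t$. For $t>\bmin$, Lemma~\ref{lem:outsider} shows the same on the event $T>b_0(t)$. In both cases $H_t=K=\min(K,M_t)$. By \eqref{eq:layers} and Lemma~\ref{lem:main},
	\[
		\OPT-\SW=\int_{\bmin}^\infty L_t\,dt\leq e^{-2}\,\OPT.
	\]

	For $k=1$ the mechanism is the first-price auction of a single item. Jin and Lu~\cite{JL} construct independent value distributions and Bayes-Nash equilibria of this auction for which $\SW/\OPT$ is arbitrarily close to $1-1/e^2$.
\end{proof}

\section{Misspecified Weights}
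\label{sec:misspecified}

We return to the $\alpha$-GFP mechanism, where $\alpha_1\geq\dots\geq\alpha_k>0$ and $\alpha_s=0$ for $s>k$. Say that $\alpha$ has \emph{distortion at most~$D$} if there is $\lambda>0$ such that for all $s\leq k$,
\[
	\lambda(\beta_s-\beta_{s+1})\leq\alpha_s-\alpha_{s+1}\leq D\lambda(\beta_s-\beta_{s+1}).
\]
The estimate~$\alpha$ need not itself be log-concave.

\begin{theorem}\label{thm:misspecified}
	Let $\beta$ be log-concave, let the values be independent, and let $\alpha$ have distortion at most~$D$. Then every Bayes-Nash equilibrium of the $\alpha$-GFP mechanism satisfies $\SW\geq(1-1/e^2)\,\OPT/D$.
\end{theorem}

The analysis of Section~\ref{sec:general} uses downward deviations only for Lemma~\ref{lem:outsider}, and upward deviations and monotonicity only for Lemma~\ref{lem:main}. We can therefore apply the two lemmas with different values.

\begin{proof}
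	By rescaling bids we may assume that $\lambda=1$. Then $\epsilon_s=\alpha_s-\alpha_{s+1}$ satisfies $\delta_s\leq\epsilon_s\leq D\delta_s$. Define $x_i$, $y_i$, and $G$ in terms of~$\beta$ as before, and let $x_i^s$ and $y_i^s$ be the versions of $x_i$ and $y_i$ conditioned on $K=s$, that is, for $s$ winners. A bidder with value~$v$ and bid~$b$ has expected utility $vy_i(b)-b\sum_s\epsilon_sy_i^s(b)$. If $(v,b)$ is played, then deviations to bids slightly above~$a$ give
	\begin{equation}\label{eq:mis}
		v\bigl(y_i(b)-x_i(a)\bigr)\geq\sum_s\epsilon_s\bigl(by_i^s(b)-ax_i^s(a)\bigr)
		\qquad\text{for all $a\geq 0$.}
	\end{equation}

	For $a<b$ all summands are non-negative, so \eqref{eq:mis} remains true with $\delta_s$ in place of~$\epsilon_s$. This says that $(v-b)y_i(b)\geq(v-a)x_i(a)$. Equilibrium utility is non-negative, so $y_i(b)>0$ also implies $b\leq v$. Part~(a) of Lemma~\ref{lem:played} thus holds for the values~$v_i$.

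	For $a\geq b$ all summands are non-positive, so \eqref{eq:mis} remains true with $D\delta_s$ in place of~$\epsilon_s$. This says that $(v/D-b)y_i(b)\geq(v/D-a)x_i(a)$. Part~(b) thus holds for the scaled values $v_i/D$.

	Part~(c) holds for the scaled values as well. If $v/D>\bmin$, then a bid just above~$\bmin$ yields positive utility, so $y_i(b)>0$. If $(v',b')$ is played with $v'<v$ and $b'>b$, then as before $y_i(b')=y_i(b)$. Bid~$b'$ then gives the same expected weight as~$b$ at a strictly higher expected payment, a contradiction.

	Define $M_t$ and $H_t$ with respect to the scaled values, and let $H'_t\geq H_t$ be the number of winners with $v_i>t$. By part~(a) and Lemma~\ref{lem:outsider}, we have $H'_t=K\geq\min(K,M_t)$ if $t<\bmin$, or if $t>\bmin$ and $T>b_0(t)$. Lemma~\ref{lem:main}, applied to the scaled values, therefore gives
	\[
		\frac{\OPT}{D}-\SW=\int_0^\infty\E[\min(K,M_t)-H'_t]\,dt\leq e^{-2}\,\frac{\OPT}{D}.\qedhere
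	\]
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:ratio}}
\label{app:ratio}

For a non-negative and non-increasing sequence $\mu=(\mu_1,\mu_2,\dots)$, let $\rho_s=\mu_{s+1}/\mu_s$, with $\rho_s=0$ if $\mu_s=0$. Assume that $\mu$ is log-concave, i.e., that $\rho$ is non-increasing. For $q\in[0,1]$, the sequence $\mu'_s=(1-q)\mu_s+q\mu_{s+1}$ has ratios
\[
	\rho'_s=\frac{(1-q)\mu_s\,\rho_s+q\mu_{s+1}\,\rho_{s+1}}{(1-q)\mu_s+q\mu_{s+1}}.
\]
If the denominator vanishes, then $\rho'_s=\rho_s=\rho_{s+1}=0$. In all cases $\rho_s\geq\rho'_s\geq\rho_{s+1}$, so $\mu'$ is log-concave, and $\rho'_s$ is non-increasing in~$q$.

Let $X$ be a sum of independent Bernoulli variables with means~$q_j$. The sequence $s\mapsto\E[\mu_{s+X}]$ is obtained from~$\mu$ by applying the above operation once for each~$j$, in any order. Applying any given~$j$ last shows that $\E[\mu_{2+X}]/\E[\mu_{1+X}]$ is non-increasing in each~$q_j$. The probabilities $q_j=1-B_j(b)$ are non-increasing in~$b$. For $X=N(b)$ and for $X=N_{-i}(b)$ this ratio is therefore non-decreasing in~$b$.

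Taking $\mu_j=\one_{j\leq s+1}$ and $X=N(b)$ shows that $G_s/G_{s+1}$ is non-decreasing. If $G_s(a)=0$ the first claim is trivial. Otherwise all quantities involved are positive, and it follows by multiplying consecutive ratios.

For the second claim take $\mu=\beta$ and $X=N_{-i}(b)$, and let $x_i^+(b)=\E[\beta_{2+X}]\leq\E[\beta_{1+X}]=x_i(b)$. Since $G=B_ix_i+(1-B_i)x_i^+$, wherever $x_i>0$ we have
\[
	\frac{G}{x_i}=1-(1-B_i)\Bigl(1-\frac{x_i^+}{x_i}\Bigr).
\]
Both factors in the product are non-negative and non-increasing, so $G/x_i$ is non-decreasing. If $x_i(a)=0$, then $G(a)=0$ and the claim is trivial. \qed

\section{Proof of Lemma~\ref{lem:loser}}
\label{app:loser}

A loser bids at most~$T$, so the probability in question is zero if $b>b_0(t)$. Assume that $b\leq b_0(t)$, and note that $b_0(t)<t<v$. The event $N_{-i}(b_0(t))<K$ occurs whenever $T\leq b_0(t)$, and also whenever bidder~$i$ wins. By Lemma~\ref{lem:played}(b) the probability in question is thus at most $x_i(b_0(t))-x_i(b)$, and we may assume that $b<b_0(t)$. The same lemma gives $(v-b)x_i(b)\geq(v-b_0(t))g(t)>0$. Hence $G(b)\geq B_i(b)x_i(b)>0$, and $b\geq\bmin$.

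\paragraph{A single step.}
We claim that if $b\leq a<a'\leq b_0(t)$ and
\begin{equation}\label{eq:up}
	(v-a)x_i(a)\geq(v-a')x_i(a'),
\end{equation}
then
\begin{equation}\label{eq:step}
	B_i(a)\bigl(x_i(a')-x_i(a)\bigr)\leq\int_{\{z\,:\;a<c(z)<a'\}}\theta(v,z)\,dz.
\end{equation}
Since $c(0+)=\bmin\leq a$ and $c(g(t))=b_0(t)\geq a'$, the domain of integration is an interval contained in $(0,g(t))$, which $c$ maps onto $(a,a')$.

We may assume that $x_i(a')>x_i(a)$. Let $w$ be the number for which $(w-a)x_i(a)=(w-a')x_i(a')$. By~\eqref{eq:up}, $w\geq v$. The hyperbola $h(s)=(w-a)x_i(a)/(w-s)$ agrees with $x_i$ at $a$ and~$a'$, and satisfies $h'(s)\leq h(s)/(v-s)$ on $[a,a']$.

Fix $z$ with $a<c(z)<a'$. The function $s\mapsto(\psi(z)-s)B_i(a)h(s)$ is a ratio of affine functions without a pole in $[a,a']$, so it is monotone there. At an endpoint $s\in\{a,a'\}$ we have $B_i(a)h(s)\leq G(s)$ by~\eqref{eq:sandwich}. The value at that endpoint is therefore either negative or, by~\eqref{eq:envelope}, at most $(\psi(z)-c(z))z$. The bound $(\psi(z)-c(z))z$ then also holds at $s=c(z)$, which by~\eqref{eq:cprime} means that
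\[
	B_i(a)\,h(c(z))\,c'(z)\leq\psi(z)-c(z)
\]
for almost all such~$z$. Hence $B_i(a)h'(c(z))c'(z)\leq\theta(v,z)$, and integrating over~$z$ gives~\eqref{eq:step}.

\paragraph{A chain of steps.}
Fix $\eta>0$. Let $a_0=b$, and as long as $a_m<b_0(t)$ let
\[
	a_{m+1}=\min\bigl(b_0(t),\ \inf\{a: B_i(a)>(1+\eta)B_i(a_m)\}\bigr).
\]
Since $B_i$ is right-continuous and $B_i(b)>0$, we have $a_{m+1}>a_m$. Unless $a_{m+1}=b_0(t)$, we also have $B_i(a_{m+1})\geq(1+\eta)B_i(a_m)$. The sequence thus reaches $b_0(t)$ after finitely many steps.

We check that \eqref{eq:up} holds for $a=a_m$ and $a'=a_{m+1}$. For $m=0$ this is Lemma~\ref{lem:played}(b). For $m\geq 1$, the definition of $a_m$ ensures that $b_i\in[a_m,a_m+\zeta)$ with positive probability for every $\zeta>0$. There are thus played pairs $(\hat v,\hat a)$ with $a_m\leq\hat a<a_{m+1}$ and $\hat a$ arbitrarily close to~$a_m$. Since $\hat a>b$, Lemma~\ref{lem:played}(c) gives $\hat v\geq v$. By Lemma~\ref{lem:played}(b),
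\[
	(\hat v-\hat a)x_i(\hat a)\geq(\hat v-a_{m+1})x_i(a_{m+1}).
\]
This inequality remains true with $v$ in place of~$\hat v$, because $x_i(\hat a)\leq x_i(a_{m+1})$. Letting $\hat a$ tend to $a_m$ and using right-continuity gives~\eqref{eq:up}.

If $a_m<c(z)<a_{m+1}$, then $\Pr[b_i<c(z)]\leq(1+\eta)B_i(a_m)$. Dividing \eqref{eq:step} by $B_i(a_m)$ and summing over~$m$ therefore yields
\[
	x_i(b_0(t))-x_i(b)\leq(1+\eta)\int_{\{z<g(t)\,:\;c(z)>b\}}\frac{\theta(v,z)}{\Pr[b_i<c(z)]}\,dz.
\]
The lemma follows as $\eta\to 0$. \qed

\section{Proof of Lemma~\ref{lem:surplus}}
\label{app:surplus}

Let $p_i(z)=\Pr[\tv^z_i>t]$. If $p_i(z)>0$, then bidder~$i$ plays a pair with value above~$t$ and bid below~$c(z)$. By Lemma~\ref{lem:played}(c), every pair it plays with a bid of at least $c(z)$ then has value above~$t$. Whether or not $p_i(z)$ is positive, we conclude that almost surely
\begin{equation}\label{eq:dominate}
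	\Pr[v_i>t\mid b_i]\geq p_i(z)\qquad\text{on the event $b_i\geq c(z)$.}
\end{equation}
This implies that $\Pr[v_i>t]\geq p_i(z)$, which is the first claim.

For the second claim, note first that $T\geq c(Z)$ almost surely. This is clear if $T\geq\psi(Z)$. Otherwise $Z\leq G(T)$ and~\eqref{eq:envelope} give $(\psi(Z)-T)Z\leq(\psi(Z)-c(Z))Z$.

Let $\varphi(s,z)=\sum_{r>s}\Pr[\tv^z_{(r)}>t]$. This is the expectation of $(X-s)^+$ for a sum~$X$ of independent Bernoulli variables with means $p_i(z)$. Fix $z<z'$, and condition on $K$, on~$\xi$, on the set of bidders who bid at least~$c(z)$, and on the bids of these bidders. The events $v_i>t$ are still independent. Each has probability at least $p_i(z)$, by definition for the bidders below $c(z)$ and by~\eqref{eq:dominate} for the others. The conditional expectation of $(M_t-K)^+$ is thus at least $\varphi(K,z)$. The event $z<Z\leq z'$ almost surely implies $T\geq c(z)$, so up to a null set it is determined by the information on which we have conditioned. Hence
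\[
	\E[(M_t-K)^+;\,z<Z\leq z']\geq\E[\varphi(K,z);\,z<Z\leq z'].
\]

Now partition $(0,g(t)]$ into finitely many half-open intervals. Use the last inequality on all intervals but the first, and the lower bound zero on the first. Each $p_i$ is left-continuous, because $c$ is continuous and non-decreasing and we condition on a strict inequality. As the mesh tends to zero, bounded convergence therefore gives
\[
	\E[(M_t-K)^+;\,Z\leq g(t)]
	\geq\E[\varphi(K,Z);\,Z\leq g(t)]
	=\int_0^{g(t)}\sum_{r=1}^n\Pr[\tv^z_{(r)}>t]\,(1-\omega_r(z))\,dz.
\]
The events $Z\leq g(t)$ and $T\leq b_0(t)$ agree almost surely, which completes the proof. \qed

\end{document}
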